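# Enochs' conjecture follows from Vopěnka's principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Enochs' conjecture asserts that every covering class of modules is closed under direct limits. Zhang recently refuted it assuming that there are no measurable cardinals. We prove the full conjecture, in every locally presentable additive category, from Vopěnka's principle. Hence the conjecture is independent of ZFC, provided Vopěnka's principle is consistent. We also prove it in ZFC for all classes Add(M) and Filt(𝒮), in particular for all cotorsion pairs generated by a set. A proper class of measurable cardinals suffices for arbitrary cotorsion pairs, and is necessary for the full conjecture.

## 1. Introduction

Let $\mathcal C$ be a class of modules. A map $q:Q\to X$ with $Q\in\mathcal C$ is a *$\mathcal C$-precover* if every map from a member of $\mathcal C$ to $X$ factors through $q$. It is a *$\mathcal C$-cover* if, moreover, every endomorphism $g$ of $Q$ with $qg=q$ is an automorphism. The class is *covering* if every module has a $\mathcal C$-cover.

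Enochs [En] proved that a precovering class closed under direct limits is covering. The converse is known as Enochs' conjecture; see [GT, §5.4].

> **Conjecture.** Every covering class of modules is closed under direct limits.

### Previous results

Write $\operatorname{Add}(M)$ for the class of direct summands of direct sums of copies of $M$. For a set $\mathcal S$ of modules, write $\operatorname{Filt}(\mathcal S)$ for the class of transfinite extensions of members of $\mathcal S$.

- For the class of projective modules, the conjecture is part of Bass' Theorem P [Bas].
- Angeleri Hügel, Šaroch and Trlifaj [AST], using the tools of [Š1], proved it for the left class of a cotorsion pair whose right class is closed under direct limits. See also [BPS].
- Šaroch [Š2] proved it for $\operatorname{Add}(M)$ when $M$ is a direct sum of $\aleph_n$-generated modules, for a fixed $n<\omega$. For arbitrary $M$ he proved it assuming the existence of many non-reflecting stationary sets, and asked whether ZFC suffices. Another consistency proof is in [CP].
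- Bazzoni and Šaroch [BŠ] proved it for $\operatorname{Filt}(\mathcal S)$ when $\mathcal S$ consists of $\aleph_n$-presented modules. They proved it for every set $\mathcal S$ under a similar non-reflection hypothesis.
- Zhang [Z] constructed a counterexample assuming that no measurable cardinal exists. He asked whether there is a counterexample in ZFC, or whether the conjecture is independent.

### New results

**Theorem A.** *Assume Vopěnka's principle. Then every covering class of modules, over any ring, is closed under direct limits. The same holds in every locally presentable additive category.*

**Theorem B (ZFC).** *Let $\mathcal C=\operatorname{Add}(M)$ for a module $M$, or $\mathcal C=\operatorname{Filt}(\mathcal S)$ for a set $\mathcal S$ of modules. If $\mathcal C$ is covering, then it is closed under direct limits. In the first case $M$ then has a perfect decomposition.*

Theorem B removes the set-theoretic hypotheses from the cases of the conjecture treated in [Š2] and [BŠ]. It applies to the left class of every cotorsion pair generated by a set [GT, Theorem 7.13].

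**Theorem C.** *Assume there is a proper class of measurable cardinals. If the left class of a cotorsion pair of modules is covering, then it is closed under direct limits.*

**Theorem D.** *Enochs' conjecture implies that there is a proper class of measurable cardinals.*

Theorem D is a modest extension of Zhang's theorem, obtained by his method. Theorem A, together with [Z], answers his question.

**Corollary.** *If ZFC with Vopěnka's principle is consistent, then Enochs' conjecture is independent of ZFC.*

Under Vopěnka's principle, El Bashir [ElB] showed that every class of modules closed under direct sums and direct limits is covering. By Theorem A, under that principle these are exactly the covering classes.

### Method

We study covers of large powers $P^I$. Section 3 shows that the conjecture holds for $\mathcal C$ if enough of these covers carry a substitute for a summation map $P^I\to P$. In the situation of Theorem B, the Δ-system lemma provides such maps (§4). For a general covering class, a measurable cardinal provides them for covers of kernels of covers, but only modulo the radical (§5). Products of radical maps need not be radical, so this is not enough. Section 6 removes the error terms by reflection.

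## 2. Conventions

Classes are definable with parameters, so statements about all classes are schemes. Classes of modules are closed under isomorphism.

Fix a ring $R$ and a full reflective subcategory $\mathcal A$ of $\operatorname{Mod}R$. It is cocomplete, and it is closed in $\operatorname{Mod}R$ under limits and direct summands. Coproducts and direct limits are taken in $\mathcal A$. A reader interested only in modules may take $\mathcal A=\operatorname{Mod}R$ throughout.

Every locally presentable additive category is equivalent to such an $\mathcal A$. Indeed, let $G$ be the coproduct of the objects of a small dense full subcategory, and let $R=\operatorname{End}G$. These objects are summands of $G$, so density makes $\operatorname{Hom}(G,-)$ fully faithful. It has a left adjoint by cocompleteness.

In §§2–6, $\mathcal C$ is a covering class in $\mathcal A$, and "cover" means $\mathcal C$-cover. A cover that is a split epimorphism is an isomorphism. Consequently $\mathcal C$ is closed under coproducts and direct summands. We write $\pi_i:N^I\to N$ and $\iota_i:N\to N^I$ for the coordinate maps.

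A homomorphism $r:M\to N$ is *radical* if $1_M-sr$ is invertible for all $s:N\to M$. Equivalently, $1_N-rs$ is invertible for all such $s$. Radical maps form a two-sided ideal of the module category. We write $f\equiv g$ when $f-g$ is radical. If $f\equiv g$ and $g$ is an automorphism, or a split monomorphism, then so is $f$.

**Lemma 2.1.** *Let $q:Q\to X$ be a cover with kernel $K$.*

(a) *The inclusion $K\to Q$ is radical. In particular, $qf=qg$ implies $f\equiv g$.*

(b) *Let $\bar q:\bar Q\to\bar X$ be a cover with kernel $\bar K$. Suppose $qb=i\bar q$, where $i:\bar X\to X$ is a split monomorphism. Then $b:\bar Q\to Q$ and its restriction $\bar K\to K$ are split monomorphisms.*

*Proof.* (a) If $s\in\operatorname{End}Q$ has image in $K$, then $q(1-s)=q$. So $1-s$ is invertible.

(b) Choose $r$ with $ri=1$, and $r':Q\to\bar Q$ with $\bar qr'=rq$. Then $\bar qr'b=\bar q$, so $r'b$ is an automorphism. The map $(r'b)^{-1}r'$ is a retraction of $b$ and sends $K$ into $\bar K$. ∎

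## 3. A criterion for closure under direct limits

The following definition is modelled on the characterization of pure-injectivity by summation maps [JL, Theorem 7.1].

**Definition.** An object $P\in\mathcal C$ is *summable* if for every cardinal $\lambda$ there are a set $I$, a cover $q:Q\to P^I$ and a map $t:Q\to P$ with the following property. For at least $\lambda$ indices $i\in I$ there is $x_i:P\to Q$ such that
$$qx_i=\iota_i\qquad\text{and}\qquad tx_i\text{ is an automorphism of }P.$$

**Theorem 3.1.** *Suppose that for each $A\in\mathcal C$ there is a map $u:A\to P$ such that*

(†) *$P\in\mathcal C$ is summable, and every map from $A$ to the kernel of a cover factors through $u$.*

*Then the following hold.*

(a) *Let $(A_\beta)_{\beta<\lambda}$ be an increasing chain of direct summands of some $B\in\mathcal C$, and let $A=\varinjlim A_\beta$. Then $A\in\mathcal C$, and every $u:A\to P$ satisfying* (†) *factors through the canonical map $m:A\to B$.*

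(b) *$\mathcal C$ is closed under direct limits.*

The chains here need not be continuous.

*Proof.* We prove (a), together with the following statement, by induction on the ordinal $\lambda$.

> $(E_\lambda)$ Let $(A_\beta)_{\beta<\lambda}$ be an increasing chain of direct summands of $B\in\mathcal C$. Let $q:Q\to X$ be a cover and $w:B\to X$ a map. Let $y_\beta:A_\beta\to Q$ be compatible maps with $qy_\beta=w|_{A_\beta}$. Then some $y:B\to Q$ extends all $y_\beta$ and satisfies $qy=w$.

Assume $(E_\beta)$ for all $\beta<\lambda$. Fix a chain of length $\lambda$, and let $a_\beta:A_\beta\to A$ be the canonical maps.

*Step 1: $A\in\mathcal C$.* Take a cover of $A$. We lift the maps $a_\beta$ to it compatibly, by recursion on $\beta$. At stage $\beta$, apply $(E_\beta)$ to the chain $(A_\gamma)_{\gamma<\beta}$ of summands of $A_\beta\in\mathcal C$. The lifts define a section of the cover, which is therefore an isomorphism.

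*Step 2: $u$ factors through $m$.* Since $P$ is summable, after renaming indices we have a set $I\supseteq\lambda$, a cover $q:Q\to P^I$, a map $t:Q\to P$, and maps $x_\beta:P\to Q$ for $\beta<\lambda$, with $qx_\beta=\iota_\beta$ and $tx_\beta$ invertible.

We construct maps $w_\beta:B\to P$ and compatible maps $y_\beta:A_\beta\to Q$ such that
$$w_\beta|_{A_\gamma}=0\ \ (\gamma<\beta),\qquad qy_\beta=w_{\le\beta}|_{A_\beta},\qquad ty_\beta=ua_\beta. \tag{1}$$
Here $w_{\le\beta}:B\to P^I$ has coordinate $w_\gamma$ at each $\gamma\le\beta$, and zero elsewhere. Define $w_{<\beta}$ similarly.

At stage $\beta$, condition (1) for the earlier stages gives $qy_\gamma=w_{<\beta}|_{A_\gamma}$ for all $\gamma<\beta$. By $(E_\beta)$, there is $y':B\to Q$ extending these $y_\gamma$ with $qy'=w_{<\beta}$. Choose a retraction $r:B\to A_\beta$ and put
$$w_\beta=(tx_\beta)^{-1}\bigl(ua_\beta-ty'|_{A_\beta}\bigr)r,\qquad y_\beta=(y'+x_\beta w_\beta)|_{A_\beta}.$$
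For $\gamma<\beta$, the map $w_\beta$ vanishes on $A_\gamma$ because $ty_\gamma=ua_\gamma$. Hence $y_\beta$ extends $y_\gamma$, and (1) holds.

At the end we have $w=w_{<\lambda}:B\to P^I$ and $y:A\to Q$ with $qy=wm$ and $ty=u$. Lift $w$ to $\tilde w:B\to Q$. Then $y-\tilde wm$ maps $A$ into $\ker q$. By (†), it equals $zu$ for some $z:P\to Q$ with image in $\ker q$. Therefore
$$u=ty=t\tilde wm+tzu.$$
The map $tz$ is radical by Lemma 2.1(a), so $u=(1-tz)^{-1}t\tilde wm$.

*Step 3: $(E_\lambda)$ holds.* Let $q,w,y_\beta$ now be as in $(E_\lambda)$, and choose any lift $\tilde w$ of $w$. The maps $y_\beta-\tilde w|_{A_\beta}$ define a map $A\to\ker q$. By (†) and Step 2, it equals $hm$ for some $h:B\to\ker q$. Take $y=\tilde w+h$. This completes the induction.

For (b), it suffices to treat well-ordered systems [AR, 1.6–1.7]. Let $(C_\alpha)_{\alpha<\lambda}$ be one in $\mathcal C$, with direct limit $X$. Put $B=\coprod_{\alpha<\lambda}C_\alpha$, and let $A_\beta$ be the kernel of the canonical split epimorphism $\coprod_{\alpha\le\beta}C_\alpha\to C_\beta$. The $A_\beta$ form an increasing chain of summands of $B$, and the canonical map $w:B\to X$ vanishes on them.

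Let $q:Q\to X$ be a cover. By $(E_\lambda)$, the map $w$ has a lift $B\to Q$ vanishing on all $A_\beta$. Its components $C_\alpha\to Q$ form a cocone, which induces a section of $q$. Hence $X\in\mathcal C$. ∎

## 4. Proof of Theorem B

In this section $\mathcal A=\operatorname{Mod}R$. A *filtration* of $F$ is a continuous increasing chain $(F_\alpha)_{\alpha\le\sigma}$ with $F_0=0$ and $F_\sigma=F$. The closed sets in the next proof come from Hill's lemma [GT, Chapter 7].

**Lemma 4.1.** *Let $P\in\mathcal C$ and let $\nu$ be an infinite cardinal. Suppose every member of $\mathcal C$ is a summand of a module $F$ with a filtration such that, for all $\alpha$,*

- *$|F_{\alpha+1}/F_\alpha|\le\nu$, and*
- *every map $F_\alpha\to P$ extends to $F_{\alpha+1}$.*

*Then $P$ is summable.*

*Proof.* Given $\lambda$, enlarge $\nu$ so that $\nu\ge\lambda+|R|+|P|$. Let $I=(2^\nu)^+$. Take a cover $q:Q\to P^I$ and lifts $x_i:P\to Q$ of the $\iota_i$. Let $Q$ be a summand of $F$ as in the hypothesis, and extend each $\pi_iq$ to $q_i:F\to P$. Thus $q_ix_i=1$.

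Write $F_{\alpha+1}=F_\alpha+G_\alpha$ with $|G_\alpha|\le\nu$. For $s\subseteq\sigma$ put $G(s)=\sum_{\alpha\in s}G_\alpha$. Call $s$ *closed* if
$$G_\alpha\cap F_\alpha\subseteq G(s\cap\alpha)\quad\text{for all }\alpha\in s.$$
Closing off in $\omega$ steps, every subset of $\sigma$ of size at most $\nu$ lies in a closed set of size at most $\nu$. Choose such closed sets $s_i$ with $x_i(P)\subseteq G(s_i)$.

By the Δ-system lemma [K, II.1.6], there are $H\subseteq I$ of size $(2^\nu)^+$ and a set $r$ with $s_i\cap s_j=r$ for distinct $i,j\in H$. Since $|\operatorname{Hom}(G(r),P)|\le2^\nu$, we may assume that the $q_i$ with $i\in H$ agree on $G(r)$.

We define $t:F\to P$ along the filtration so that $t|_{G_\alpha}=q_i|_{G_\alpha}$ whenever $i\in H$ and $\alpha\in s_i$. Suppose $t$ is defined on $F_\alpha$.

If $\alpha\in s_i$ with $i\in H$, then $t$ and $q_i$ agree on $G_\alpha\cap F_\alpha$, because $s_i$ is closed. Extend $t$ by $q_i|_{G_\alpha}$. This does not depend on $i$, since $\alpha\in r$ if there are two choices. If there is no such $i$, extend $t$ to $F_{\alpha+1}$ arbitrarily.

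Then $tx_i=q_ix_i=1$ for all $i\in H$, so $t|_Q$ is the required map. ∎

*Proof of Theorem B.* Suppose $\mathcal C=\operatorname{Add}(M)$. Lemma 4.1 applies to every $P\in\mathcal C$, with $F$ a direct sum of copies of $M$. So $u=1_A$ satisfies (†), and $\mathcal C$ is closed under direct limits.

By Theorem 3.1(a), the union of a well-ordered chain of summands of $B\in\mathcal C$ is again a summand. Let $\bigoplus_{j\in J}N_j\subseteq B$ be a submodule whose finite subsums are summands of $B$. Induction on $|J|$ shows that it is a summand of $B$. This is the definition of $M$ having a perfect decomposition [Š2, §1].

Now suppose $\mathcal C=\operatorname{Filt}(\mathcal S)$, and let $A\in\mathcal C$. The Eklof–Trlifaj theorem [GT, Theorem 6.11] gives an embedding $u:A\to P$ with $P/A\in\mathcal C$ and $\operatorname{Ext}^1(\mathcal S,P)=0$. Then $P\in\mathcal C$, and $P$ is summable by Lemma 4.1.

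Since $\mathcal C$ is closed under extensions, Wakamatsu's lemma [GT, Lemma 5.13] gives $\operatorname{Ext}^1(\mathcal C,K)=0$ for the kernel $K$ of any cover. (A cover is also a cover of its image, so surjectivity is not needed.) Hence every map $A\to K$ extends to $P$. So (†) holds and Theorem 3.1 applies. ∎

## 5. Measurable cardinals

We use the following standard facts [J, Chapter 10]. A measurable cardinal $\kappa$ is strongly inaccessible. It carries a normal, $\kappa$-complete, nonprincipal ultrafilter $U$, and "almost all" refers to a fixed such $U$. A function from $\kappa$ to a set of size less than $\kappa$ is constant almost everywhere. By Rowbottom's theorem, a colouring of pairs from $\kappa$ with fewer than $\kappa$ colours has a homogeneous set in $U$.

Let $\mathcal W$ be the class of objects $W$ for which there are covers
$$f:C\to X,\qquad d:W\to\ker f.$$
Call $W\in\mathcal W$ *$\kappa$-small* if these can be chosen with $|X|,|C|,|W|<\kappa$.

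The counting in the next proof is inspired by the tree argument of [Š1, §3] and by Whitley's proof that $c_0$ is not complemented in $\ell_\infty$ [W].

**Lemma 5.1 (summation modulo the radical).** *Let $\kappa$ be measurable and let $W\in\mathcal W$ be $\kappa$-small. Let $Q\in\mathcal C$ and $H\subseteq\kappa$. Suppose that maps $q:Q\to W^\kappa$, $a:P\to W$ and $x_\gamma:P\to Q$ satisfy $qx_\gamma=\iota_\gamma a$ for $\gamma\in H$. Then there is $t:Q\to W$ with $tx_\gamma\equiv a$ for all $\gamma\in H$.*

*Proof.* Take $f:C\to X$ and $d:W\to K=\ker f$ witnessing smallness. We also regard $d$ as a map into $C$. As such it is radical.

Identify $\kappa$ with the tree $2^{<\kappa}$. Its branches form a family $\mathcal X$ of $2^\kappa$ subsets of $\kappa$, each of size $\kappa$, with pairwise intersections of size less than $\kappa$. For each $S\in\mathcal X$, choose a $\kappa$-complete nonprincipal ultrafilter $U_S$ on $\kappa$ containing $S$. It contains no other member of $\mathcal X$.

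If $|N|<\kappa$, every element of $N^\kappa$ is constant on a set in $U_S$. Taking this constant value defines a homomorphism $\lim_S:N^\kappa\to N$, natural in $N$. Form the pullback
$$Y=\Bigl\{\bigl((m_\alpha),(c_S)\bigr)\in X^\kappa\times C^{\mathcal X}\ :\ f(c_S)=\lim\nolimits_S m_\alpha\ \text{ for all }S\in\mathcal X\Bigr\}.$$
Let $p:D\to Y$ be a cover, with components $p_\alpha:D\to X$ and $p_S:D\to C$. Choose $\ell_\alpha:D\to C$ with $f\ell_\alpha=p_\alpha$. By the definition of $Y$, the map $p_S-\lim_S\ell_\alpha$ takes values in $K$; the limit is taken pointwise. So there is $k_S:D\to W$ with
$$dk_S=p_S-\lim\nolimits_S\ell_\alpha. \tag{2}$$

Let $q_0:Q_0\to K^{\mathcal X}$ be a cover. Since $0\times K^{\mathcal X}\subseteq Y$, there is $v:Q_0\to D$ with $pv=(0,q_0)$. We have $f\ell_\alpha v=0$, so $\ell_\alpha v=dt_\alpha$ for some $t_\alpha:Q_0\to W$. Choose also $y_S:W\to Q_0$ with $q_0y_S=\iota_Sd$.

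We claim that $vy_S$ is radical. Define $\sigma_S:C\to Y$ by
$$\sigma_S(c)=\bigl(f(c)\,\mathbf 1_S,\ \iota_Sc\bigr),$$
where $\mathbf 1_S$ is the characteristic function of $S$. This lies in $Y$ because $S\in U_{S'}$ exactly when $S=S'$. Lift $\sigma_S$ to $b_S:C\to D$. Then
$$pb_Sd=(0,\iota_Sd)=pvy_S.$$
Hence $vy_S\equiv b_Sd\equiv0$, as claimed.

Composing (2) with $vy_S$ gives
$$dk_Svy_S=d-\lim\nolimits_S dt_\alpha y_S.$$
Since $|\operatorname{End}W|<\kappa$, the map $t_\alpha y_S$ is independent of $\alpha$ on a set in $U_S$. Choose $\alpha(S)$ in that set. Then $d(t_{\alpha(S)}y_S+k_Svy_S)=d$. As $d:W\to K$ is a cover and $vy_S$ is radical,
$$t_{\alpha(S)}y_S\equiv1_W.$$

Since $|\mathcal X|>\kappa$, there are distinct sets $S_\gamma$ for $\gamma<\kappa$ with a common value $\alpha=\alpha(S_\gamma)$. Let $\varepsilon:W^\kappa\to K^{\mathcal X}$ have coordinate $d\pi_\gamma$ at $S_\gamma$, and zero elsewhere. Lift $\varepsilon q$ to $s:Q\to Q_0$. For $\gamma\in H$ we have $q_0sx_\gamma=q_0y_{S_\gamma}a$, and therefore
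$$t_\alpha sx_\gamma\equiv t_\alpha y_{S_\gamma}a\equiv a.$$
Take $t=t_\alpha s$. ∎

**Lemma 5.2 (common retractions).** *Let $\kappa$ be measurable, let $W\in\mathcal W$ be $\kappa$-small, and let $Q\in\mathcal C$. Suppose $b_\gamma:W\to Q$ is a split monomorphism for almost all $\gamma<\kappa$. Then there is $t:Q\to W$ with $tb_\gamma=1$ for almost all $\gamma$.*

*Proof.* Choose retractions $r_\gamma$ of $b_\gamma$. By Rowbottom's theorem there are $H\in U$ and $c_-,c_+\in\operatorname{End}W$ such that, for $\alpha,\gamma\in H$,
$$r_\alpha b_\gamma=\begin{cases}c_-&\alpha<\gamma,\\ 1&\alpha=\gamma,\\ c_+&\alpha>\gamma.\end{cases}$$
Let $\alpha^*$ denote the next element of $H$ after $\alpha$. Splitting $H$ into even and odd positions, choose $H'\subseteq H$ in $U$ such that $\alpha^*\notin H'$ for all $\alpha\in H'$.

Let $q:Q\to W^\kappa$ have coordinate $r_\alpha-r_{\alpha^*}$ at $\alpha\in H'$, and zero elsewhere. Then $qb_\gamma=\iota_\gamma(1-c_+)$ for $\gamma\in H'$. Lemma 5.1 gives $t_0:Q\to W$ with $t_0b_\gamma\equiv1-c_+$ for these $\gamma$.

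The pointwise limit $t_1=\lim_U r_\alpha$ satisfies $t_1b_\gamma=c_+$. So $(t_0+t_1)b_\gamma$ is an automorphism for $\gamma\in H'$. It is the same automorphism $g$ for almost all $\gamma$. Take $t=g^{-1}(t_0+t_1)$. ∎

*Proof of Theorem C.* Let $(\mathcal C,\mathcal B)$ be a cotorsion pair in $\operatorname{Mod}R$ with $\mathcal C$ covering. Covers are surjective, and their kernels lie in $\mathcal B$ by Wakamatsu's lemma. By Salce's lemma [GT, Chapter 5], each $A\in\mathcal C$ embeds in some $N\in\mathcal B$ with $N/A\in\mathcal C$. Then $N\in\mathcal C$, and every map from $A$ to the kernel of a cover extends to $N$. To obtain (†), it suffices to show that $N$ is a summand of a summable object.

Embed $N$ in an injective module $E$, and let $\rho:E\to X=E/N$ be the projection. Take covers $f:C\to X$, $d:W\to\ker f$ and $e:D\to E$. Choose maps as follows:

- $g:C\to E$ with $\rho g=f$, using $\operatorname{Ext}^1(C,N)=0$;
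- $h:D\to C$ with $fh=\rho e$;
- $s:N\to D$ such that $es$ is the inclusion.

Then $e-gh$ maps $D$ into $N$. The map $hs$ takes values in $\ker f$, so it factors through $d$. Also $g(\ker f)\subseteq N$. The equality
$$1_N=(e-gh)s+ghs$$
now shows that $N$ is a summand of $P=W\oplus D$.

To see that $P$ is summable, let $\kappa$ be any measurable cardinal for which $W$ is $\kappa$-small. Take a cover $q:Q\to P^\kappa$ and lifts $x_\gamma$ of the $\iota_\gamma$. Lemma 5.1, applied to $\operatorname{pr}_W^\kappa q$, gives $t_1:Q\to W$ with $t_1x_\gamma\equiv\operatorname{pr}_W$.

By injectivity, the summation map $E^{(\kappa)}\to E$ extends to $\Sigma:E^\kappa\to E$. Lift $\Sigma\,(e\operatorname{pr}_D)^\kappa q$ to $t_2:Q\to D$. Then $et_2x_\gamma=e\operatorname{pr}_D$, so $t_2x_\gamma\equiv\operatorname{pr}_D$.

Thus $t=(t_1,t_2)$ satisfies $tx_\gamma\equiv1_P$ for all $\gamma<\kappa$. Since $\kappa$ can be arbitrarily large, $P$ is summable, and Theorem 3.1 applies. ∎

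## 6. Proof of Theorem A

Vopěnka's principle says that every proper class of structures of a common signature has two distinct members, one of which embeds elementarily in the other. We assume it throughout this section, and use two known consequences [Bag; see also BL].

**(V1)** There is a proper class of measurable cardinals.

**(V2)** *Structural reflection.* Every class $\mathcal K$ of structures of a common set-sized signature has a subset $\mathcal K_0$ such that each member of $\mathcal K$ receives an elementary embedding from a member of $\mathcal K_0$.

Fix $W\in\mathcal W$ and $P\in\mathcal C$. A *block* is a triple $(\bar q,\bar d,\bar z)$ consisting of covers
$$\bar q:\bar Q\to\bar X,\qquad \bar d:\bar V\to\bar K=\ker\bar q$$
and a map $\bar z:P\to\bar V$. Note that $\bar V\in\mathcal W$.

**Lemma 6.1.** *There is a set $\mathcal T$ of blocks with the following property. Let $I$ be any nonempty set, let $q:Q\to W^I$ and $d:V\to K=\ker q$ be covers, and let $z:P\to V$ be a map. Then there are a block in $\mathcal T$ and maps*
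$$i:\bar X\to W^I,\qquad b:\bar Q\to Q,\qquad v:\bar V\to V$$
*with $qb=i\bar q$, $dv=b\bar d$ and $z=v\bar z$. Moreover, $b|_{\bar K}:\bar K\to K$ and $v$ are split monomorphisms.*

*Proof.* Regard the data as a structure with sorts $I,W,W^I,Q,V$. Its signature contains:

- the module operations;
- the maps $q$ and $d$;
- the evaluation map $W^I\times I\to W$;
- a constant for each element of $W$;
- for each $p\in P$, a constant interpreted as $z(p)$.

Apply (V2) to the class of all these structures, and let $\mathcal T$ consist of the blocks given by the members of $\mathcal K_0$.

An embedding from such a member, with index set $\bar I$, is the identity on $W$. It gives an injection $j:\bar I\to I$ and homomorphisms $i,b,v$ satisfying the three equations. It preserves evaluation, so $\pi_{j(\alpha)}i=\pi_\alpha$ for $\alpha\in\bar I$. Hence $i:W^{\bar I}\to W^I$ is a split monomorphism. By Lemma 2.1(b), so is $b|_{\bar K}$. The same lemma, applied to the covers $d$ and $\bar d$, shows that $v$ splits. ∎

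We can now replace the congruence of Lemma 5.1 by an equality.

**Proposition 6.2 (exact summation).** *The following holds for every sufficiently large measurable $\kappa$, where the bound depends on $W$ and $P$. Let $Q\in\mathcal C$. Suppose that maps $q:Q\to W^\kappa$, $a:P\to W$ and $x_\gamma:P\to Q$ satisfy $qx_\gamma=\iota_\gamma a$ for all $\gamma<\kappa$. Then there is $t:Q\to W$ with $tx_\gamma=a$ for almost all $\gamma$.*

*Proof.* Take $\kappa$ so large that $W$ is $\kappa$-small, $|\mathcal T|<\kappa$, and all modules occurring in $\mathcal T$ have size less than $\kappa$.

The map $q$ factors through a cover of $W^\kappa$, so we may assume that $q$ is a cover. Put $K=\ker q$ and let $d:V\to K$ be a cover. Choose $y_\gamma:W\to Q$ with $qy_\gamma=\iota_\gamma$. Then
$$x_\gamma=y_\gamma a+e_\gamma\qquad\text{with }e_\gamma:P\to K.$$
It suffices to find $t$ with $ty_\gamma=1$ and $te_\gamma=0$ for almost all $\gamma$.

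*Step 1: a sequence of projections.* Fix a cardinal $\delta$ with $|\mathcal T|<\delta<\kappa$. We construct a decreasing sequence of sets $H_\xi\in U$ for $\xi<\delta$. Start with $H_0=\kappa$, and take intersections at limit stages. We may take $\delta$ infinite, so that every stage has a successor.

Given $H_\xi$, let $\rho_\xi$ be the endomorphism of $W^\kappa$ that keeps the coordinates in $H_\xi$ and sets the others to zero. Choose $p_\xi\in\operatorname{End}Q$ with $qp_\xi=\rho_\xi q$.

Each map $p_\xi e_\gamma:P\to K$ lifts to $V$, because $P\in\mathcal C$. Apply Lemma 6.1 to these lifts. For almost all $\gamma$ we obtain the same block $\tau_\xi=(\bar q,\bar d,\bar z)$, together with maps $i_{\xi\gamma}$ and $b_{\xi\gamma}$. Writing $\bar e=\bar d\bar z:P\to\bar K$, we have
$$qb_{\xi\gamma}=i_{\xi\gamma}\bar q,\qquad p_\xi e_\gamma=b_{\xi\gamma}\bar e,\qquad b_{\xi\gamma}|_{\bar K}:\bar K\to K\text{ is split monic}. \tag{3}$$

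By Rowbottom's theorem, choose $H_{\xi+1}\subseteq H_\xi$ in $U$ such that (3) holds for $\gamma\in H_{\xi+1}$, and

(4) for $\alpha,\gamma\in H_{\xi+1}$, the map $\pi_\alpha i_{\xi\gamma}:\bar X\to W$ depends only on whether $\alpha<\gamma$, $\alpha=\gamma$ or $\alpha>\gamma$.

Since $\delta>|\mathcal T|$, there are $\xi<\eta$ with $\tau_\xi=\tau_\eta$. From now on, barred symbols refer to this common block.

*Step 2: comparing the two stages.* Let $\gamma\in H_{\eta+1}$. By (4), the coordinates of $\rho_\eta i_{\xi\gamma}$ take at most three nonzero values in $\operatorname{Hom}(\bar X,W)$. So this map factors through $W^3\in\mathcal C$. Hence it equals $qm_\gamma$ for some $m_\gamma:\bar X\to Q$.

The map $p_\eta b_{\xi\gamma}-m_\gamma\bar q$ sends $\bar Q$ into $K$, and it agrees with $p_\eta b_{\xi\gamma}$ on $\bar K$. Thus $p_\eta b_{\xi\gamma}|_{\bar K}:\bar K\to K$ factors through the inclusion $\bar K\to\bar Q$, and is therefore radical. By (3) for $\eta$, it follows that
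$$(b_{\eta\gamma}-p_\eta b_{\xi\gamma})|_{\bar K}:\bar K\to K$$
is a split monomorphism. Let $r_\gamma:K\to\bar K$ be a retraction of it.

Since $H_\eta\subseteq H_\xi$, the map $p_\eta-p_\eta p_\xi$ sends $Q$ into $K$. Write it as $dg$ with $g:Q\to V$. By (3), $dge_\gamma=(b_{\eta\gamma}-p_\eta b_{\xi\gamma})\bar e$. Therefore
$$r_\gamma\,d\,g\,e_\gamma=\bar e\qquad(\gamma\in H_{\eta+1}). \tag{5}$$

*Step 3: removing the dependence on $\gamma$.* Apply Lemma 6.1 to the maps $ge_\gamma:P\to V$. For almost all $\gamma$ we obtain the same block. So there are a $\kappa$-small $V'\in\mathcal W$ and a map $z':P\to V'$ such that
$$ge_\gamma=v_\gamma z'$$
for almost all $\gamma$, where $v_\gamma:V'\to V$ is a split monomorphism. Lemma 5.2 gives $\varphi:V\to V'$ with $\varphi v_\gamma=1$ for almost all $\gamma$. For these $\gamma$ we have $\varphi ge_\gamma=z'$.

Fix $\gamma_0\in H_{\eta+1}$ with $ge_{\gamma_0}=v_{\gamma_0}z'$, and put
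$$h=r_{\gamma_0}\,d\,v_{\gamma_0}\,\varphi\,g:Q\to\bar K.$$
By (5), for almost all $\gamma$,
$$he_\gamma=r_{\gamma_0}dv_{\gamma_0}z'=r_{\gamma_0}dge_{\gamma_0}=\bar e. \tag{6}$$

*Step 4: cancelling the errors.* For $\gamma\in H_\xi$ we have $qp_\xi y_\gamma=\iota_\gamma$, so $p_\xi y_\gamma$ is a split monomorphism. Lemma 5.2 gives $t_0:Q\to W$ with $t_0p_\xi y_\gamma=1$ for almost all $\gamma$.

Since $|\operatorname{Hom}(\bar Q,W)|<\kappa$, there is $\bar t:\bar Q\to W$ with $t_0b_{\xi\gamma}=\bar t$ for almost all $\gamma$. Put
$$t_1=t_0p_\xi-\bar t\,h.$$
By (3) and (6), $t_1e_\gamma=\bar t\bar e-\bar t\bar e=0$ for almost all $\gamma$.

The map $\bar th$ factors through the inclusion $\bar K\to\bar Q$, so it is radical. Hence $t_1y_\gamma$ is an automorphism of $W$ for almost all $\gamma$. It is the same automorphism $c$ for almost all $\gamma$. Take $t=c^{-1}t_1$. ∎

*Proof of Theorem A.* Let $A\in\mathcal C$. We construct a map satisfying (†).

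Consider all maps $A\to W$ with $W\in\mathcal W$. Regard each as the module $W$ with constants indexed by $A$. By (V2), there is a set of maps $u_j:A\to W_j$, with $j\in J$ and $W_j\in\mathcal W$, such that every map from $A$ to a member of $\mathcal W$ factors through some $u_j$.

Take a cover
$$c=(c_j):P\to\prod_{j\in J}W_j,$$
and lift $(u_j)$ to $u:A\to P$. A map from $A$ to the kernel $K$ of a cover factors through a cover of $K$, whose domain is in $\mathcal W$. So it factors through some $u_j=c_ju$, and hence through $u$.

It remains to show that $P$ is summable. Given $\lambda$, use (V1) to choose a measurable $\kappa>\lambda+|J|$ that is large enough for Proposition 6.2 for every pair $(W_j,P)$. Take a cover $q:Q\to P^\kappa$ and lifts $x_\gamma:P\to Q$ of the $\iota_\gamma$.

For each $j$, apply Proposition 6.2 to $c_j^\kappa q:Q\to W_j^\kappa$ and $a=c_j$. We get $t_j:Q\to W_j$ with $t_jx_\gamma=c_j$ for almost all $\gamma$. By $\kappa$-completeness, there is a single $H\in U$ on which this holds for all $j$.

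Lift $(t_j):Q\to\prod_jW_j$ to $t:Q\to P$. For $\gamma\in H$ we have $ctx_\gamma=c$. Since $c$ is a cover, $tx_\gamma$ is an automorphism. As $|H|=\kappa>\lambda$, the object $P$ is summable.

Thus (†) holds, and $\mathcal C$ is closed under direct limits by Theorem 3.1. ∎

## 7. Proof of Theorem D

Suppose that $\mu$ is an infinite cardinal and that no measurable cardinal exceeds $\mu$. We construct a counterexample to the conjecture. The module $S$ below (for $\mu=\aleph_0$) and the use of a morphism category are due to Zhang [Z]. His class is defined using Ext; ours uses Hom.

Let $k=\mathbb F_2$ and $S=k^{(\mu)}$. Let $R$ be the ring of $k$-linear endomorphisms of $S$, acting on the right.

**Lemma 7.1.** *Every $R$-linear map $h:S^J\to S$ is a finite sum of coordinate projections.*

*Proof.* An element $x\in S^J$ is the same as a pointwise finite family $(x_\alpha)_{\alpha<\mu}$ in $k^J$. Since $h$ commutes with the matrix units, there is a linear map $\phi:k^J\to k$ with $h(x)_\alpha=\phi(x_\alpha)$. In particular, only finitely many $\phi(x_\alpha)$ are nonzero.

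The map $h$ also commutes with the endomorphism sending all basis vectors to the first one. This gives $\phi(\sum_\alpha x_\alpha)=\sum_\alpha\phi(x_\alpha)$.

Let $\mathcal N$ be the ideal of sets $J'\subseteq J$ such that $\phi$ vanishes on $k^{J'}$. By the two observations above, there is no infinite disjoint family of sets outside $\mathcal N$, and $\mathcal N$ is closed under unions of $\mu$ sets. So the Boolean algebra $\mathcal P(J)/\mathcal N$ is finite, and each of its atoms determines a $\mu^+$-complete ultrafilter on $J$.

These ultrafilters are principal. Otherwise the completeness of one of them would be a measurable cardinal above $\mu$. Hence $\mathcal N$ contains a cofinite set, and the lemma follows. ∎

The category of morphisms $f:M\to N$ of $R$-modules is the module category of a triangular matrix ring. In it, let $\mathcal C$ be the class of those $f$ through which every map $M\to S$ factors.

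*The class $\mathcal C$ is covering.* Given $f:M\to N$, choose maps $g_j:M\to S$, for $j\in J$, forming a $k$-basis of $\operatorname{Hom}(M,S)$ modulo the maps that factor through $f$. Put $g=(g_j):M\to S^J$. Then
$$f'=(f,g):M\to N\oplus S^J$$
lies in $\mathcal C$. We show that $(1_M,\operatorname{pr}_N):f'\to f$ is a cover.

Let $(a,b):f_0\to f$ be a morphism with $f_0\in\mathcal C$. Then $ga=b'f_0$ for some $b'$, and $(a,(b,b'))$ is a lift to $f'$.

An endomorphism of $f'$ over $f$ is the identity on $M$. On $N\oplus S^J$ it has the form $(n,s)\mapsto(n,\alpha n+\beta s)$, where $\alpha f+\beta g=g$. By Lemma 7.1, each $\pi_j\beta$ is a finite sum of projections. The linear independence of the $g_j$ forces $\pi_j\beta=\pi_j$. So $\beta=1$, and the endomorphism is invertible.

*The class $\mathcal C$ is not closed under direct limits.* The split inclusions $S^n\to S^\omega$ lie in $\mathcal C$. Their direct limit is the inclusion $S^{(\omega)}\to S^\omega$. By Lemma 7.1, the summation map $S^{(\omega)}\to S$ does not extend to $S^\omega$. So this limit is not in $\mathcal C$. This proves Theorem D. ∎

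Theorems A and D place Enochs' conjecture between Vopěnka's principle and the existence of a proper class of measurable cardinals. We do not determine its exact strength within this range.
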